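# The Mullins–Sekerka flow is well posed for Reifenberg flat interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence, uniqueness, stability and instant analyticity for the Mullins–Sekerka flow starting from any sufficiently Reifenberg flat interface, in every dimension. The hypothesis is scale invariant. It covers compact $C^1$ interfaces, graphs in the critical Sobolev space, and fractals of infinite perimeter. Consequences include well-posedness in the critical space $BUC^1$, global solutions for small Lipschitz graphs, and self-similar solutions from all nearly flat cones. The same results hold for the one-phase Hele-Shaw flow with surface tension, for surface diffusion, and for the Willmore flow.

## 1. Introduction

### 1.1 The flows

Let $n=d+1\ge2$. An *interface* is a nonempty closed set $\Gamma\subset\mathbb R^n$ with a splitting of its complement into disjoint open *phases* $\Omega^\pm$ such that $\partial\Omega^\pm=\Gamma$. For a smooth interface, $\nu$ is the unit normal pointing into $\Omega^+$, $A=\nabla_\Gamma\nu$, $H=\operatorname{tr}A$, and $V$ is the normal velocity.

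Fix $a_\pm\ge0$ with $a_++a_-=1$. The Mullins–Sekerka flow is
$$
V=a_+\partial_\nu u^+-a_-\partial_\nu u^-,\qquad \Delta u^\pm=0\ \text{ in }\Omega^\pm\cap D,\qquad u^\pm=H\ \text{ on }\Gamma. \tag{MS}
$$
The case $a_+=a_-$ is the usual two-phase model. The case $a_+a_-=0$ is the one-phase Hele-Shaw flow driven by surface tension. We require $u^\pm$ to be bounded, and work in any one of three settings.

* **(A)** $D$ is a bounded smooth domain containing $\Gamma$, with the homogeneous Neumann condition on $\partial D$.
* **(B)** $D=\mathbb R^n$, $\Gamma$ is compact, and the flux through large spheres is zero.
* **(C)** $D=\mathbb R^n$ and $\limsup_{\rho\to\infty}|\Omega^\pm\cap B_\rho|/|B_\rho|>0$ for both phases. This includes Lipschitz graphs.

We also treat surface diffusion and the Willmore flow:
$$
V=\Delta_\Gamma H,\qquad\qquad V=\Delta_\Gamma H+H|A|^2-\tfrac12H^3 .
$$
Put $m=3$ for (MS) and $m=4$ for these two flows. Each flow is invariant under $\Gamma(t)\mapsto\lambda\Gamma(\lambda^{-m}t)$, with $D$ dilated as well.

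A *smooth flow* is a solution with two properties at each time $t_*$:

* $\Gamma(t_*)$ has a uniform tubular neighbourhood, and $A$ and all its derivatives are bounded.
* For $t$ near $t_*$, $\Gamma(t)$ is a normal graph over $\Gamma(t_*)$ whose space-time derivatives are all bounded.

For compact interfaces this is the usual notion.

### 1.2 Previous results

**Two-phase Mullins–Sekerka.** Classical solutions were constructed by Chen, Hong and Yi [6] for $C^{3+\alpha}$ data, and by Escher and Simonett [9] for $C^{2+\alpha}$ data. The $L^p$ theory of Prüss and Simonett [18] also needs at least $C^2$ data.

The lowest regularity known to me is due to Escher, Matioc and Matioc [8]. They treat graphs in the plane with data in $H^r(\mathbb R)$, $3/2<r<2$. They identify $BUC^1$ and $H^{3/2}$ as critical spaces, and their theorem reaches neither.

Otto, Schubert and Westdickenberg [17] describe an extension of [8] to three dimensions as "possible albeit challenging". Their decay theorem takes as a hypothesis that a solution is smooth once it becomes a small Lipschitz graph. The weak existence theories surveyed in [17] need initial data of finite perimeter.

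**One-phase problem.** H. Q. Nguyen [16] proved local well-posedness for graphs in $H^r(\mathbb R^d)$, $r>1+d/2$. Dong and Kwon [7] obtained global solutions for small data in these spaces. Both papers include gravity. At critical regularity, self-similar solutions are known from planar corners of angle near $\pi$ (Agrawal and Patel [1]) and from nearly flat circular cones in $\mathbb R^3$ [19].

**Fourth-order flows.** Koch and Lamm [13] treat entire graphs with small Lipschitz constant. Chen, Hu and Nguyen [4] treat Lipschitz graphs that are close to their mollifications in the Lipschitz norm. LeCrone, Shao and Simonett [15] treat $C^{1+\alpha}$ hypersurfaces. For the Willmore flow of smooth two-dimensional surfaces, Kuwert and Schätzle [14] bound the lifespan in terms of the $L^2$ concentration of curvature.

**Reifenberg flat data.** Hershkovits [11] solved the problem for mean curvature flow. His proof uses the parabolic maximum principle, which fails for all the flows above.

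### 1.3 New results

Let $b_\Gamma=\pm\operatorname{dist}(\cdot,\Gamma)$ in $\Omega^\pm$, and set
$$\mathbf d(\Gamma,\Gamma')=\sup_{\mathbb R^n}|b_\Gamma-b_{\Gamma'}|.$$
This dominates the Hausdorff distance. We call $\Gamma$ **$(\varepsilon,R)$-flat** if for every $p\in\Gamma$ and every finite $r\in(0,R]$ there is a unit vector $e=e(p,r)$ such that
$$
|b_\Gamma(y)-(y-p)\cdot e|\le\varepsilon r\qquad\text{for } y\in B_r(p). \tag{1.1}
$$
Up to factors of $2$, this is the usual Reifenberg condition that $\{y\in B_r(p):\pm(y-p)\cdot e>\varepsilon r\}\subset\Omega^\pm$. In setting (A) we include in the definition that $\operatorname{dist}(\Gamma,\partial D)\ge R$.

The vector $e$ may rotate indefinitely as $r\to0$. For example, Koch snowflakes with a small angle are flat in this sense, although they are nowhere graphs and have dimension greater than one (see [11]).

**Theorem 1.** *Fix one of the flows and $\beta\in(0,1)$. There are positive constants $\varepsilon_0,\varepsilon_1,c,C,C^{(k)}$, depending only on $n$ and $\beta$ (and $k$), with $C\varepsilon_0\le\varepsilon_1$, such that the following holds. Let $\Gamma_0$ be $(\varepsilon,R)$-flat with $0<\varepsilon\le\varepsilon_0$ and $0<R\le\infty$. Put $T=cR^m$.*

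**(i) Existence.** *There is a smooth flow $\Gamma(t)$, $0<t<T$, real analytic in space and time, with*
$$
\mathbf d(\Gamma(t),\Gamma_0)\le C\varepsilon t^{1/m},\qquad |A|\le C\varepsilon t^{-1/m},\qquad |\nabla^kA|\le C^{(k)}t^{-(k+1)/m}. \tag{1.2}
$$
*Each $\Gamma(t)$ is $(C\varepsilon,R/2)$-flat.*

**(ii) Uniqueness.** *Let $\tilde\Gamma$ be a smooth flow on $(0,T')$. Suppose there are $R'>0$ and $\tau_k\to0$ such that $\tilde\Gamma(\tau_k)$ is $(\varepsilon_1,R')$-flat and $\mathbf d(\tilde\Gamma(\tau_k),\Gamma_0)\to0$. Then $\tilde\Gamma=\Gamma$ on $(0,\min(T,T'))$.*

**(iii) Stability.** *If $\Gamma_0'$ is also $(\varepsilon_0,R)$-flat and $\rho=\mathbf d(\Gamma_0,\Gamma_0')$, then*
$$
\mathbf d(\Gamma(t),\Gamma'(t))\le C\big(\rho+\rho^{1-\beta}t^{\beta/m}\big),\qquad 0<t<T. \tag{1.3}
$$

The hypothesis is necessary for this kind of smoothing. Suppose $\Gamma(t)$ stays within $\varepsilon t^{1/m}$ of $\Gamma_0$ and, at scale $t^{1/m}$, is locally a single graph with curvature at most $\varepsilon t^{-1/m}$. Then its tangent planes give (1.1) for $\Gamma_0$ at radius $r\approx t^{1/m}$, with constant $C\varepsilon$.

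**Corollary 2.** *For each of the flows, in every dimension:*

*(a) Theorem 1 applies to every compact $C^1$ interface and to the graph of every $f_0\in H^{1+d/2}(\mathbb R^d)$. It applies with $T=\infty$ to the graph of every continuous $f_0$ with small Zygmund seminorm $\sup_{x,y}|f_0(x+y)+f_0(x-y)-2f_0(x)|/|y|$.*

*(b) For every $f_0\in BUC^1(\mathbb R^d)$ there are $T>0$ and a unique graphical solution $f\in C([0,T];BUC^1)$ that is a smooth flow for $t>0$. It depends continuously on $f_0$.*

*(c) If $\|\nabla f_0\|_\infty$ is small, the solution is a graph for all time, and $\|\nabla f(t)\|_\infty\le C\|\nabla f_0\|_\infty$.*

*(d) If $\Gamma_0$ is an $(\varepsilon_0,\infty)$-flat cone, then $\Gamma(t)=t^{1/m}\Gamma(1)$. If $\Gamma_0'$ is $(\varepsilon_0,\infty)$-flat and $\mathbf d(\Gamma_0,\Gamma_0')<\infty$, then $t^{-1/m}\Gamma'(t)\to\Gamma(1)$ as $t\to\infty$.*

*(e) If a smooth flow has maximal time $T_*$ and $\Gamma(t)$ is $(\varepsilon_0,R)$-flat, then $T_*-t\ge cR^m$.*

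We do not treat large corner angles, uniqueness among weak solutions, or persistence of the $H^{1+d/2}$ norm. In particular, (c) supplies the strong solutions discussed in [17], but does not identify them with the weak solutions used there.

### 1.4 Method and credit

The starting point is the work of Chen, Hu and Nguyen [5] on a different equation, the two-phase Muskat problem, for graphs whose gradient has a logarithmic Dini modulus. They freeze the geometry at the point of evaluation and compare the bulk elliptic solution with an explicit half-space solution. The error is absorbed by a Schauder estimate for the third-order parabolic operator.

Reifenberg flat data have no slope to freeze. We therefore freeze separately at each scale $r$, and only for a time $r^m$. The comparison errors are never summed over scales, so no Dini condition appears. Instead, passing from one scale to the next is a contraction.

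Iteration over smooth approximations, and a separation estimate of the form (1.3), appear in [11]. The approximations are a variant of those of Hong and Wang [12]. Analyticity comes from Angenent's parameter trick [2]. The proofs use only classical elliptic theory [10] and basic Littlewood–Paley theory [3].

**Notation.** $B_r'$ is a ball in $\mathbb R^d$, and $\Lambda=(-\Delta)^{1/2}$ on $\mathbb R^d$. Throughout,
$$S=m+\tfrac52,\qquad s\in\{\tfrac32,\tfrac52\},\qquad\text{so that } s+m\in\{S-1,S\}.$$
In Sections 2–5, constants depend only on $n$ unless indicated otherwise.

## 2. Almost planar interfaces

Let $\delta>0$ be small. A smooth interface $\Sigma$ is **$\delta$-planar** if the following holds at each $p\in\Sigma$. In coordinates $(x,z)\in T_p\Sigma\times\mathbb R\nu(p)$ centred at $p$, and inside the cylinder $\{|x|,|z|<1/\delta\}$, the phases are $\{\pm(z-\varphi_p(x))>0\}$ with $\|\varphi_p\|_{C^{12}}\le\delta$. In setting (A), the cylinders must lie in $D$.

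Put $X_p(x)=(x,\varphi_p(x))$ and, for $\sigma\le S$,
$$\|g\|_\sigma=\sup_{p\in\Sigma}\|g\circ X_p\|_{C^\sigma(B_1')}.$$
The chart transitions have uniformly bounded derivatives up to order $11$. Hence $\|g\circ X_p\|_{C^\sigma(B'_{1/(2\delta)})}\le C\|g\|_\sigma$.

The normal coordinates $(q,z)\mapsto q+z\nu(q)$ map $\Sigma\times(-4,4)$ diffeomorphically onto $\{|b_\Sigma|<4\}$. In each chart they are $C\delta$-close to the identity in $C^{11}$. For small $h$ we write
$$\Sigma_h=\{q+h(q)\nu(q):q\in\Sigma\},$$
with the induced phases.

Two elementary remarks will be used. First, suppose $\Gamma,\Gamma'$ have Hausdorff distance at most $\ell$, and $b_\Gamma,b_{\Gamma'}$ have the same sign wherever $|b_\Gamma|>\ell$. Then
$$\mathbf d(\Gamma,\Gamma')\le3\ell. \tag{2.1}$$
In particular, $\mathbf d(\Sigma_h,\Sigma_{\tilde h})\le3\|h-\tilde h\|_\infty$.

Second, if $\Gamma$ is $(\frac18,R)$-flat with $R<\infty$, each point of $\Omega^\pm$ is within distance $R$ of a ball of radius $R/8$ contained in $\{\pm b_\Gamma>R/8\}$. So condition (C) passes from $\Gamma$ to every $\Gamma'$ with $\mathbf d(\Gamma,\Gamma')\le R/8$. This covers all the interfaces constructed below.

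**Lemma 3 (change of coordinates).** *Let $\kappa$ be small. Suppose $\Psi:B_4'\times(-1,1)\to\mathbb R^n$ satisfies $\|\Psi-\mathrm{id}\|_{C^9}\le\kappa$, and $g,\tilde g$ have $C^S(B_5')$ norm at most $\kappa$. Over $B_3'$, the preimages of their graphs under $\Psi$ are graphs of functions $h,\tilde h$, and*
$$
\|h\|_{C^S}\le C\kappa,\qquad \|h-\tilde h\|_\infty\le2\|g-\tilde g\|_\infty,\qquad \|h-\tilde h\|_{C^{S-1}}\le C\|g-\tilde g\|_{C^{S-1}}.
$$

*Proof.* Write $\Psi=(X,Z)$ and $G=Z-g\circ X$. Then $\|G-z\|_{C^S}\le C\kappa$. The implicit function theorem for $G(x,h(x))=0$ gives $h$ and the first bound. The other two follow from
$$
(h-\tilde h)(x)\int_0^1\partial_zG\big(x,\tilde h+\sigma(h-\tilde h)\big)\,d\sigma=(g-\tilde g)\big(X(x,\tilde h(x))\big),
$$
because the integral is $C\kappa$-close to $1$ in $C^{S-1}$. ∎

For the rest of this section, $\Sigma$ is $\delta$-planar. The constant in the next lemma is independent of $D$ and of the large-scale shape of $\Sigma$.

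**Lemma 4 (Dirichlet problem).** *Let $\Omega$ be a phase of $\Sigma$ and $U=\overline\Omega\cap\{|b_\Sigma|\le2\}$. Let $g\in C^{s+1}(\Sigma)$, and let $f\in C^{s-1}(\overline\Omega)$ be supported in $\{|b_\Sigma|\le1\}$. The problem*
$$\Delta u=f\ \text{ in }\Omega\cap D,\qquad u=g\ \text{ on }\Sigma$$
*has a unique bounded solution in each of the settings (A), (B), (C), and*
$$\|u\|_{L^\infty(\Omega\cap D)}+\|u\|_{C^{s+1}(U)}\le C(\|g\|_{s+1}+\|f\|_{C^{s-1}}).$$

*Proof.* Let $w$ be bounded, continuous and subharmonic in $\Omega\cap D$, with $w\le0$ on $\Sigma$. In (A) and (B), assume also that $w$ is harmonic and satisfies the side condition near $\partial D$ or near infinity. We claim that $w\le0$.

* In (A), use the strong maximum principle and Hopf's lemma. Every component of $\Omega\cap D$ touches $\Sigma$, since $D$ is connected.
* In (B), if $\Omega$ is unbounded, $w$ has a limit at infinity. By the flux condition, this limit equals the mean of $w$ over each large sphere. So the supremum is attained, and the strong maximum principle applies.
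* In (C), extend $w_+$ by zero. It is bounded and subharmonic on $\mathbb R^n$, and vanishes on a set of upper density $\kappa>0$. The mean value inequality gives $\sup w_+\le(1-\kappa)\sup w_+$.

This proves the claim and uniqueness. The argument applies to any smooth interface in these settings.

Let $\gamma=4|b_\Sigma|-b_\Sigma^2$ on $U$, and $\gamma=4$ on the rest of $\Omega$. Then $\gamma$ is $C^{1,1}$ and superharmonic, with $\Delta\gamma=-2+O(\delta)\le-1$ in $U$. Applying the claim to $\pm u-\|g\|_\infty-\|f\|_\infty\gamma$ gives
$$|u|\le\|g\|_\infty+4\|f\|_\infty.$$
Local Schauder estimates give the bound in $C^{s+1}(U)$.

Existence is classical in (A) and in bounded phases. In (C), use Perron's method with the barriers $\pm(\|g\|_\infty+\|f\|_\infty\gamma)$. In the exterior phase of (B), the bounded solution has zero flux when $n=2$. When $n\ge3$, add to the decaying solution a suitable multiple of one minus the capacitary potential. ∎

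Let $\nu_h$ and $H_h$ be the normal and mean curvature of $\Sigma_h$. For small $y\in\mathbb R^n$, let $V(h,y)$ be the velocity that the flow prescribes on $\Sigma_h+y$. All three are pulled back to $\Sigma$. The translation $y$ matters only in (A). A family $\Sigma_{h(t)}$ solves the flow exactly when
$$
\partial_th=F(h):=\frac{V(h,0)}{\nu\cdot\nu_h}. \tag{2.2}
$$
Put $\mathcal Ng=-a_+\partial_\nu u^++a_-\partial_\nu u^-$, where $u^\pm$ are the harmonic extensions of $g$ from $\Sigma$. Let $\mathcal L_0=-\mathcal N\Delta_\Sigma$ if $m=3$, and $\mathcal L_0=\Delta_\Sigma^2$ if $m=4$.

**Lemma 5.** *There is $\rho_0>0$ such that $\nu_h$, $(\nu\cdot\nu_h)^{-1}$ and $V(h,y)$ extend to holomorphic maps from the complex domain $\{\|h\|_{s+m}<\rho_0,\ |y|<\rho_0\}$ into $C^s(\Sigma)$, bounded by $C$. With $\mathcal L=-F'(0)$,*
$$
\|F(0)\|_s\le C\|A\|_{s+m-2},\qquad \|(\mathcal L-\mathcal L_0)g\|_s\le C\delta\|g\|_{s+m}.
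$$

*Proof.* In a chart, the metric, normal and curvature of $\Sigma_h$ are built from $h,\nabla h,\nabla^2h$ by sums, products, and reciprocals and square roots of functions close to $1$. Hölder spaces are Banach algebras, so these quantities are bounded and holomorphic in $h$. In particular this holds for $H_h\in C^{s+m-2}$.

We claim that $V(h,y)=\mathcal M(h,y)H_h$ for a bounded holomorphic family of linear operators $\mathcal M:C^{s+m-2}\to C^s$. For $m=4$ this is now clear.

For $m=3$, fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=1$ and use the Hanzawa map
$$\Phi(q+z\nu(q))=q+z\nu(q)+\zeta(z)\big(h(q)\nu(q)+y\big),$$
extended by the identity. It pulls the Laplacian back to $\Delta+\mathcal B(h,y)$. The coefficients of $\mathcal B$ are rational functions of $\nabla\Phi$ and $\nabla^2\Phi$, supported in $\{|b_\Sigma|\le1\}$. Thus $\mathcal B:C^{s+1}(U)\to C^{s-1}$ is holomorphic in $(h,y)$, with norm at most $C(\|h\|_{s+m}+|y|)$.

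By Lemma 4 and a Neumann series, the solution of $(\Delta+\mathcal B)u=0$, $u|_\Sigma=g$, depends boundedly and holomorphically on $(h,y)$. So does its transformed normal derivative $\nu_h\cdot(\nabla\Phi)^{-T}\nabla u$. This proves the claim, with $\mathcal M(0,0)=-\mathcal N$.

The bound on $F(0)$ follows. Now differentiate $F(h)=(\nu\cdot\nu_h)^{-1}\mathcal M(h,0)H_h$ at $h=0$. The derivative of $H_h$ is $-\Delta_\Sigma-|A|^2$. All other terms act on $H_0=O(\delta)$, so they are $O(\delta)$ by Cauchy's estimates. For $m=4$ we also use $\mathcal M(0,0)=\Delta_\Sigma+O(\delta)$. ∎

The next lemma is our version of the freezing argument of [5].

**Lemma 6 (freezing).** *For each $L\ge10$, the following holds if $\delta\le\delta(L)$. Let $p\in\Sigma$ and $|x_0|\le100L$. Suppose $g\in C^{s+m}(\Sigma)$ and $v\in C^{s+m}(\mathbb R^d)$ satisfy $g\circ X_p=v$ on $B_L'(x_0)$. Then, with $C$ independent of $L$,*
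$$
\|(\mathcal Lg)\circ X_p-\Lambda^mv\|_{C^s(B_2'(x_0))}\le\frac CL\big(\|g\|_{s+m}+\|v\|_{C^{s+m}}\big).
$$

*Proof.* Let $K$ be the sum of the two norms on the right. By Lemma 5, we may replace $\mathcal L$ by $\mathcal L_0$. For $m=4$, the coefficients of $\Delta_\Sigma^2$ differ from those of $\Delta^2$ by $O(\delta)$, which suffices.

Let $m=3$. Let $u$ be the harmonic extension of $-\Delta_\Sigma g$ to $\Omega^+\cap D$. Let $\tilde u$ be the Poisson extension of $-\Delta v$ to $\{z>0\}$. On the upper half ball $B_L^+$ centred at $(x_0,0)$, set
$$W(x,z)=u(x,z+\varphi_p(x))-\tilde u(x,z).$$
Lemma 4 and interior estimates bound $u$ by $CK$ in $C^{s+1}$ on this region. Every term of $\Delta W$ contains a derivative of $\varphi_p$. Therefore
$$
\|W\|_\infty\le CK,\qquad \|\Delta W\|_{C^{s-1}}+\|W(\cdot,0)\|_{C^{s+1}}\le C\delta K.
$$
The boundary Schauder estimate, rescaled from the unit half ball, gives
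$$\|\nabla W\|_{C^s(B^+_{L/2})}\le CL^{-1}\big(K+L^{s+1}\delta K\big).$$
Take $\delta\le L^{-5}$. At $z=0$ we have $-\partial_z\tilde u=\Lambda^3v$. On $\Sigma$, the derivatives $\partial_\nu u$ and $\partial_zu$ differ by $O(\delta K)$ in $C^s$. Hence $-\partial_\nu u=\Lambda^3v+O(K/L)$ on $B_2'(x_0)$.

The lower phase is symmetric. Add the two results with weights $a_\pm$. ∎

## 3. The linear problem

On $[0,\tau]$ with $\tau\le1$, let $Y^\sigma$ be the Banach space of maps $G$ that are continuous in time for the supremum norm and have $\|G\|_{Y^\sigma}=\sup_t\|G(t)\|_\sigma<\infty$. Let
$$E^s=\{h\in Y^{s+m}:\partial_th\in Y^s\},\qquad E=E^{5/2},\qquad Y=Y^{5/2}.$$
By interpolation, each $h\in E$ is continuous in time with values in $C^{S-1}$. Lemma 5, used with both values of $s$, then shows that $\mathcal Lh\in Y$. For the same reason, $F(h)\in Y$ when $h$ is small.

We use the same notation on $\mathbb R^d$, where we need three facts.

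**(F1)** The problem $\partial_tu+\Lambda^mu=G$, $u(0)=u_0$, has a unique solution in $E^s$, and $\|u\|_{E^s}\le C(\|u_0\|_{C^{s+m}}+\|G\|_{Y^s})$.

**(F2)** $\|e^{-\Lambda^m/2}u_0\|_{C^{s+m}}\le C\|u_0\|_\infty$.

**(F3)** If $|\chi|\le1$ and $|\nabla^k\chi|\le C/L$ for $1\le k\le10$, then $\|[\Lambda^m,\chi]v\|_{C^s}\le CL^{-1/2}\|v\|_{C^{s+m}}$.

For (F1) and (F2), recall that $C^\sigma=B^\sigma_{\infty,\infty}$ for noninteger $\sigma>0$. On the dyadic block of frequency $2^k\ge1$, the operator $e^{-t\Lambda^m}$ has $L^\infty$ norm at most $Ce^{-ct2^{mk}}$. On the low-frequency block, $\Lambda^m$ is convolution with an integrable kernel. Duhamel's formula on each block gives both statements.

For $m=4$, (F3) is Leibniz's rule. For $m=3$, write $[\Lambda^3,\chi]=-\Lambda[\Delta,\chi]-[\Lambda,\chi]\Delta$. The first term is $O(1/L)$. For the second, use
$$[\Lambda,\chi]w(x)=c_d\,\mathrm{p.v.}\!\int\frac{(\chi(x)-\chi(x+y))\,w(x+y)}{|y|^{d+1}}\,dy.$$
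The part of the numerator that is even in $y$ has $C^s_x$ norm at most $C\min(|y|^2/L,|y|/L,1)\|w\|_{C^{s+1}}$. Integration gives the factor $CL^{-1}\log L$, which proves (F3).

**Proposition 7.** *For each $\eta>0$, the following holds if $\Sigma$ is $\delta$-planar with $\delta$ small enough. For $h_0\in C^S(\Sigma)$ and $G\in Y$, the problem $\partial_th+\mathcal Lh=G$, $h(0)=h_0$, has a unique solution $h\in E$. For both values of $s$,*
$$
\|h\|_{E^s}\le C(\|h_0\|_{s+m}+\|G\|_{Y^s}), \tag{3.1}
$$
*and, if $\tau\ge\frac12$,*
$$
\|h(\tfrac12)\|_{s+m}\le C(\|h_0\|_\infty+\|G\|_{Y^s})+\eta\|h_0\|_{s+m}. \tag{3.2}
$$
*The constant $C$ does not depend on $\eta$.*

*Proof.* We take $L$ large and then $\delta\le\delta(L)$.

*Estimates.* Let $h\in E$ be a solution and work in the chart $X_p$. Take cutoffs $\chi,\tilde\chi$ at scale $L$, equal to $1$ on $B_L'$ and $B_{4L}'$, and supported in $B_{2L}'$ and $B_{8L}'$, respectively. With $v=\tilde\chi h$,
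$$
(\partial_t+\Lambda^m)(\chi h)=\chi G+\chi(\Lambda^mv-\mathcal Lh)+[\Lambda^m,\chi]v.
$$
By Lemma 6 and (F3), the last two terms have $Y^s$ norm at most $CL^{-1/2}\|h\|_{E^s}$. Apply (F1), take the supremum over $p$, and absorb this error. This proves (3.1) and uniqueness.

If we estimate the contribution of the initial value by (F2) instead, we get
$$\|h(\tfrac12)\|_{s+m}\le C(\|h_0\|_\infty+\|G\|_{Y^s})+CL^{-1/2}\|h\|_{E^s}.$$
Together with (3.1), this gives (3.2) for large $L$.

*Existence.* Choose a maximal $L$-separated set $\{p_j\}\subset\Sigma$. Choose $\phi_j$ supported in $B_{2L}(p_j)$, with $\sum\phi_j^2=1$ on $\Sigma$, satisfying the bounds of (F3) in the charts. Their supports have bounded overlap.

In the chart $X_{p_j}$, let $u_j$ solve the flat problem with data $(\phi_jh_0,\phi_jG)$. Put $h=\sum\phi_ju_j$ and $K=\|h_0\|_S+\|G\|_Y$. Then $h(0)=h_0$ and $\|h\|_E\le CK$.

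Fix $q\in\Sigma$. The sum of the terms with $|p_j-q|>5L$ vanishes on $B_{3L}(q)$. By Lemma 6 with $v=0$, this sum contributes $O(K/L)$ to $(\partial_t+\mathcal L)h$ near $q$. There are boundedly many other terms. For each of them, Lemma 6 in the chart $X_{p_j}$ and (F3) give
$$(\partial_t+\mathcal L)(\phi_ju_j)=\phi_j^2G+O(KL^{-1/2})\quad\text{in } C^{5/2}\text{ near }q.$$
So the linear map $(h_0,G)\mapsto(h(0),(\partial_t+\mathcal L)h)$ is within $CL^{-1/2}$ of the identity of $C^S\times Y$. It is therefore onto. ∎

## 4. The nonlinear problem at one scale

**Proposition 8.** *There is $C_0\ge1$ such that, for each $\eta>0$, the following holds for all small enough $\delta$. Let $\Sigma$ be $\delta$-planar, let $\alpha=\|A_\Sigma\|_{S-2}$, and let $h_0$ be real with $\|h_0\|_S\le\delta$.*

*(a) Equation (2.2) has a solution $h\in E$ on $[0,1]$ with $h(0)=h_0$, and*
$$
\|h\|_E\le C_0(\|h_0\|_S+\alpha),\qquad \|h(\tfrac12)\|_S\le C_0(\|h_0\|_\infty+\alpha)+\eta\|h_0\|_S.
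$$

*(b) The difference $w$ of two such solutions satisfies*
$$
\sup_t\|w(t)\|_{S-1}\le C_0\|w(0)\|_{S-1},\qquad \|w(\tfrac12)\|_{S-1}\le C_0\|w(0)\|_\infty+\eta\|w(0)\|_{S-1}.
$$

*(c) The family $\Sigma_{h(t)}$, $0<t<1$, is a real analytic smooth flow. For $t\ge t_*>0$ it satisfies $|\nabla^kA|\le C(k,t_*)$.*

*(d) Any smooth flow on an interval $[0,\tau)$ that starts from $\Sigma_{h_0}$ agrees with $\Sigma_{h(t)}$ while both exist.*

*Proof.* We introduce a small parameter $\mu=(\lambda,\xi)\in\mathbb C\times\mathbb C^n$ and solve
$$
\partial_th=F_\mu(t,h):=\frac{(1+\lambda)V(h,t\xi)-\xi\cdot\nu_h}{\nu\cdot\nu_h},\qquad h(0)=h_0. \tag{4.1}
$$
For $\mu=0$ this is (2.2). Write $F_\mu(t,h)=F(0)-\mathcal Lh+Q_\mu(t,h)$. Lemma 5 and Cauchy's estimates give $\|Q_\mu(t,0)\|_s\le C|\mu|$ and
$$
\|Q_\mu(t,h)-Q_\mu(t,\tilde h)\|_s\le C\big(|\mu|+\|h\|_{s+m}+\|\tilde h\|_{s+m}\big)\|h-\tilde h\|_{s+m} \tag{4.2}
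$$
for small arguments. The Cauchy estimates are uniform in $t$, so $(h,\mu)\mapsto Q_\mu(\cdot,h)$ is holomorphic from a ball of $E\times\mathbb C^{n+1}$ to $Y$.

Send $h$ to the solution of the linear problem with data $(h_0,F(0)+Q_\mu(\cdot,h))$. Fix a small dimensional constant $\rho_1$, then $\mu_1\ll\rho_1$, and take $\delta\ll\rho_1$. Since $\alpha\le C\delta$, (3.1) and (4.2) show that for $|\mu|<\mu_1$ this map is a uniform contraction of the ball of radius $\rho_1$ in $E$. Its fixed point $h^\mu$ is holomorphic in $\mu$, and real for real $\mu$. Put $h=h^0$.

The same estimates give the following uniqueness statement.

> **(U)** On any subinterval, two $C^1$ solutions of the equation in (4.1) with the same initial value and with $\sup_t\|\cdot\|_S\le\rho_1$ coincide.

Such solutions belong to $E$ by the equation itself, so (3.1) applies to their difference.

*(a), (b).* The first bound in (a) follows from (3.1) and (4.2) by absorption. It gives $\|h\|_E\le C\delta$, and hence $\|Q_0(h)\|_Y\le C\delta(\|h_0\|_S+\alpha)$. Now (3.2), with $\eta/2$ in place of $\eta$, gives the second bound.

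The difference $w$ solves the linear equation with a source of $Y^{3/2}$ norm at most $C\delta\|w\|_{E^{3/2}}$. So (3.1) and (3.2) with $s=\frac32$ give (b).

*(c).* Let $\mu$ be real. By Lemma 3,
$$\Sigma_{h((1+\lambda)t)}-t\xi=\Sigma_{k(t)},\qquad \|k(t)\|_S\le C(\delta+|\xi|)\le\rho_1,$$
as long as $t\le1$ and $(1+\lambda)t\le1$. The function $k$ is $C^1$ by the implicit function theorem. Comparing normal velocities shows that it solves (4.1). By (U), $k=h^\mu$.

Fix $t_*\in(0,1)$ and $p\in\Sigma$. For small $x\in T_p\Sigma$, choose $\lambda=t/t_*-1$ and $\xi=x/t_*$. The identity above says that $p+x+h^\mu(t_*,p)\nu(p)\in\Sigma_{h(t)}$. Thus, in the coordinates at $p$, the flow is the graph of
$$f(t,x)=h^{(t/t_*-1,\;x/t_*)}(t_*,p).$$
This function is holomorphic and bounded by $\rho_1$ on $\{|t-t_*|+|x|<\mu_1t_*\}$, uniformly in $p$. Cauchy's estimates prove (c).

*(d).* Suppose the flows agree up to time $t'$. At that time they are Euclidean graphs with $C^S$ norm $O(\delta)$ in the coordinates at each $p$. The smooth flow keeps this property for a short further time, uniformly in $p$. By Lemma 3, it remains a normal graph over $\Sigma$ with norm $O(\delta)\le\rho_1$. By (U), the flows agree beyond $t'$. The set of times of agreement is closed, which proves (d). ∎

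Any time slice of a smooth flow becomes $\delta$-planar after dilation. So (d), with $h_0=0$, gives **forward uniqueness**: two smooth flows that agree at one time agree at all later common times.

## 5. Passing between scales

Let $\Gamma_0$ be $(\varepsilon,R)$-flat. Let $\psi\ge0$ be a smooth radial mollifier supported in the unit ball. Put
$$b_r=b_{\Gamma_0}*\psi_r,\qquad \Sigma^r=\Sigma^r[\Gamma_0]=\{b_r=0\},$$
with phases $\{\pm b_r>0\}$.

**Lemma 9.** *If $\varepsilon\le c\delta^3$ and $r\le c\delta R$, then $r^{-1}\Sigma^r$ is $\delta$-planar, and its second fundamental form satisfies $\|A\|_{S-2}\le C_1\varepsilon$. Moreover $\mathbf d(\Sigma^r,\Gamma_0)\le C_1\varepsilon r$. Here $C_1$ depends only on $n$.*

*Proof.* Scale to $r=1$. Since $|b_1-b_{\Gamma_0}|\le1$, the two functions have the same sign where $|b_{\Gamma_0}|>1$. So we need only work near $\Gamma_0$.

Let $p\in\Gamma_0$ and $10\le K\le4/\delta$. Use coordinates centred at $p$ with vertical axis $e(p,4K)$. Mollification preserves affine functions, so (1.1) gives
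$$\|b_1-z\|_{C^{13}}\le CK\varepsilon\quad\text{on }\{|x|,|z|<K\}.$$
In this cylinder $\Sigma^1$ is therefore a graph of $C^{13}$ norm at most $CK\varepsilon$, with the positive phase above it.

Taking $K=10$ and using (2.1) gives the two bounds. Now take $K=4/\delta$ and pass to the tangent plane at a point of $\Sigma^1$ near $p$. This is a rotation by an angle $O(K\varepsilon)$. The new graph function has $C^{12}(B'_{1/\delta})$ norm at most $CK^2\varepsilon\le\delta$. ∎

For a function $h$ on $\Sigma^r$, define the scale-invariant norm
$$|h|_{r,\sigma}=\|r^{-1}h(r\,\cdot)\|_\sigma,$$
computed on $r^{-1}\Sigma^r$. Note that $\|h\|_\infty\le r|h|_{r,\sigma}$. We may assume $C_1\ge202$.

**Lemma 10.** *For each $\theta\in(0,\frac12]$ there are $C_\theta,c_\theta>0$ with the following property. Let $\varepsilon,r$ be as in Lemma 9. Let $\Gamma_0,\Gamma_0'$ be $(\varepsilon,R)$-flat with $\mathbf d(\Gamma_0,\Gamma_0')\le\varepsilon r$. Put $\Sigma=\Sigma^r[\Gamma_0]$ and $\Sigma'=\Sigma^{\theta r}[\Gamma_0']$.*

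*If $M\ge1$ and $|g|_{\theta r,S}\le M\varepsilon\le c_\theta$, then $\Sigma'_g=\Sigma_h$, where*
$$
\|h\|_\infty\le(C_1+\theta M)\varepsilon r,\qquad |h|_{r,S}\le C_\theta M\varepsilon. \tag{5.1}
$$
*For two such functions $g,\tilde g$,*
$$
\|h-\tilde h\|_\infty\le2\theta r\,|g-\tilde g|_{\theta r,S-1},\qquad |h-\tilde h|_{r,S-1}\le C_\theta|g-\tilde g|_{\theta r,S-1}. \tag{5.2}
$$

*Proof.* Scale to $r=1$. All the interfaces involved lie within distance $1$ of $\Gamma_0$, and have the same phases as $\Gamma_0$ outside that neighbourhood.

Centre coordinates at $p\in\Gamma_0$, with vertical axis $e(p,100)$. Both $b_{\Gamma_0}$ and $b_{\Gamma_0'}$ are within $101\varepsilon$ of $z$ on $B_{100}$. As in Lemma 9, both $\Sigma$ and $\Sigma'$ are graphs in $\{|x|,|z|<20\}$. Their heights are at most $101\varepsilon$, and their $C^{13}$ norms are at most $C_\theta\varepsilon$.

The transition map between their normal coordinates is thus $C_\theta\varepsilon$-close to the identity in $C^9$. In these coordinates $\|g\|_{C^S}\le C_\theta M\varepsilon$. Lemma 3 gives $h$, the second bound in (5.1), and (5.2).

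Finally, each point of $\Sigma'_g$ is within $\|g\|_\infty\le\theta M\varepsilon$ of $\Sigma'$. Each point of $\Sigma'$ is within $202\varepsilon$ of $\Sigma$. This gives the first bound in (5.1). ∎

Changing scale costs the large factor $C_\theta$ in the high norms, but gains the factor $\theta$ in the supremum norm. In Proposition 8, the high norms enter the estimates at time $\frac12$ only with the arbitrarily small coefficient $\eta$. This is why the iteration closes.

## 6. Proof of Theorem 1

Assume $R<\infty$ until the last step.

**Step 1: constants.** Make the following choices in order.

1. $M=2C_0(C_1+1)$.
2. $\theta\le\frac12$ with $\theta M\le1$ and $3C_0\theta^\beta\le1$.
3. $\eta=\theta/C_\theta$, and $\delta$ as in Proposition 8 for this $\eta$.
4. $\varepsilon_1\le c\delta^3$ with $M\varepsilon_1\le c_\theta$ and $C_\theta M\varepsilon_1\le\delta$.
5. $r_0=c\delta R$, as in Lemma 9.

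From now on, constants may depend on $\beta$. Put
$$r_j=\theta^jr_0,\qquad t_j=\tfrac12\sum_{i\ge j}r_i^m,\qquad T=t_0.$$
Then $t_j-t_{j+1}=r_j^m/2$, and $cr_j\le t^{1/m}\le r_j$ for $t\in[t_{j+1},t_j]$. Steps 2–4 apply to every $\varepsilon\le\varepsilon_1$.

**Step 2: the contraction.** Let
$$\mathcal A_j=\mathcal A_j[\Gamma_0]=\{(\Sigma^{r_j})_h:\ |h|_{r_j,S}\le M\varepsilon\},$$
with the metric $d_j=|h-\tilde h|_{r_j,S-1}$. This space is nonempty and has diameter at most $C\varepsilon$. It is complete, because Hölder bounds pass to uniform limits.

Take an element of $\mathcal A_{j+1}$. By Lemma 10, it is a graph over $\Sigma^{r_j}$ of norm at most $C_\theta M\varepsilon\le\delta$. Proposition 8, rescaled by $r_j$, evolves it for a time $r_j^m$, with
$$|h(t)|_{r_j,S}\le C\varepsilon. \tag{6.1}$$
At time $r_j^m/2$, Proposition 8(a), Lemma 9 and (5.1) give
$$|h|_{r_j,S}\le C_0(2C_1+\theta M)\varepsilon+\eta C_\theta M\varepsilon\le\big(C_0(2C_1+1)+1\big)\varepsilon\le M\varepsilon.$$
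So evolution for time $r_j^m/2$ defines a map $\mathcal T_j:\mathcal A_{j+1}\to\mathcal A_j$. By Proposition 8(b) and (5.2), its Lipschitz constant is at most
$$2C_0\theta+\eta C_\theta\le3C_0\theta\le\theta^{1-\beta}. \tag{6.2}$$

Lemma 10 allows two different initial interfaces. The same argument therefore shows that this evolution maps
$$\mathcal A_{j+1}[\Gamma_0']\ \text{ into }\ \mathcal A_j[\Gamma_0]\qquad\text{whenever }\mathbf d(\Gamma_0,\Gamma_0')\le\varepsilon r_j. \tag{6.3}$$

**Step 3: existence.** By (6.2), for each $j$ the sequence $\mathcal T_j\cdots\mathcal T_{k-1}(\Sigma^{r_k})$ is Cauchy in $\mathcal A_j$ as $k\to\infty$. The limits satisfy
$$Z_j\in\mathcal A_j,\qquad Z_j=\mathcal T_jZ_{j+1}. \tag{6.4}$$
The diameters of the $\mathcal A_j$ are bounded. So (6.2) also shows that any sequence satisfying (6.4) for all $j\ge J$ equals $(Z_j)$ for $j\ge J$.

On $[t_{j+1},t_j]$, define $\Gamma(t)$ as the evolution of $Z_{j+1}$. This piece continues as an analytic smooth flow up to time $t_j+r_j^m/2$. By Proposition 8(d), the continuation agrees with the next piece. Hence $\Gamma$ is an analytic smooth flow on $(0,T)$.

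We denote it by $\mathsf S_t^R\Gamma_0$. It does not depend on the admissible value of $\varepsilon$, because the sets $\mathcal A_j$ increase with $\varepsilon$.

**Step 4: estimates.** The first two bounds in (1.2) follow from (6.1), (2.1) and Lemma 9. For the third, apply Proposition 8(c) on the intervals
$$[t_{j+1}+r_{j+1}^m/4,\ t_j+r_j^m/4].$$
They cover $(0,T)$, and on each of them the rescaled elapsed time lies in $[\theta^m/4,3/4]$.

Let $t\in[t_{j+1},t_j]$ and $q\in\Gamma(t)$. In $B_{4r_j}(q)$, the interface is a single graph with curvature at most $C\varepsilon/r_j$. So (1.1) holds for $\Gamma(t)$ at radii $r\le r_j$, with $e=\nu(q)$ and constant $C\varepsilon$.

For $r_j\le r\le R/2$, let $p\in\Gamma_0$ be nearest to $q$. Use the direction $e(p,2r)$ of $\Gamma_0$ and the bound $\mathbf d(\Gamma(t),\Gamma_0)\le C\varepsilon r_j$. This shows that $\Gamma(t)$ is $(C\varepsilon,R/2)$-flat. We also obtain
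$$
|b_{\Gamma_0}(y)-(y-q)\cdot\nu(q)|\le C\varepsilon t^{1/m}\qquad\text{for }q\in\Gamma(t),\ |y-q|\le t^{1/m}. \tag{6.5}
$$
This proves (i).

**Step 5: stability.** Take $\varepsilon=\varepsilon_1$. Let $\Gamma_0,\Gamma_0'$ be $(\varepsilon_1,R)$-flat, with $\rho=\mathbf d(\Gamma_0,\Gamma_0')>0$. If $\rho>\varepsilon_1r_0$, then (1.3) follows from (1.2).

Otherwise, let $k$ be the largest index with $\rho\le\varepsilon_1r_k$, so that $r_k\le C\rho$. For $t\le t_k$, (1.3) again follows from (1.2). By (6.3) and Proposition 8(d), both $\Gamma(t_k)$ and $\Gamma'(t_k)$ lie in $\mathcal A_k[\Gamma_0]$.

Let $t\in[t_{j+1},t_j]$ with $j<k$. Apply (6.2) from level $k$ to level $j+1$. Then apply (5.2) and the first bound in Proposition 8(b). The result is
$$\mathbf d(\Gamma(t),\Gamma'(t))\le Cr_j\theta^{(1-\beta)(k-j)}=Cr_k^{1-\beta}r_j^\beta\le C\rho^{1-\beta}t^{\beta/m}.$$
This proves (iii), even for $(\varepsilon_1,R)$-flat data. We now fix $\varepsilon_0=\varepsilon_1/C$, where $C\ge1$ is the constant in (i) and (iii).

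**Step 6: smooth initial data.** Let $\tilde\Gamma$ be a smooth flow on $[0,T')$ whose initial value $\Gamma_0$ is $(\varepsilon_1,R)$-flat. We claim that $\tilde\Gamma(t)=\mathsf S^R_t\Gamma_0$ while both exist.

Dilate by $1/r_j$ about a point $p\in\Gamma_0$ and let $j\to\infty$. The rescaled signed distance of $\Gamma_0$ converges locally uniformly to that of its tangent plane. Hence the dilates of $\Sigma^{r_j}$ converge locally smoothly to that plane. So do the dilates of $\tilde\Gamma(t_j)$, because the flow is smooth up to $t=0$ and $t_j=o(r_j)$. Both convergences are uniform in $p$.

By Lemma 3, $\tilde\Gamma(t_j)\in\mathcal A_j$ for large $j$, where we use $\varepsilon=\varepsilon_1$. By Proposition 8(d), this sequence satisfies (6.4). Thus $\tilde\Gamma(t_j)=Z_j$ for large $j$, and forward uniqueness proves the claim.

**Step 7: uniqueness.** Let $\tilde\Gamma$ be as in (ii). Decrease $R'$ so that $R'\le R/2$. For fixed small $t>0$, Steps 6 and 5 give
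$$\tilde\Gamma(\tau_k+t)=\mathsf S_t^{R'}\tilde\Gamma(\tau_k)\longrightarrow\mathsf S_t^{R'}\Gamma_0.$$
So $\tilde\Gamma(t)=\mathsf S^{R'}_t\Gamma_0$ for small $t$. The same argument applies to $\Gamma$, which is $(\varepsilon_1,R/2)$-flat at all times. The two flows therefore agree for small $t$, and by forward uniqueness they agree throughout.

If $R=\infty$, uniqueness shows that the flows constructed for finite values of $R$ are compatible. Their union is the global solution. ∎

## 7. Proof of Corollary 2

**(a)** A compact $C^1$ interface is $(\varepsilon_0,R)$-flat for small $R$, because its normal is uniformly continuous.

Suppose $|f_0(x+y)+f_0(x-y)-2f_0(x)|\le\kappa|y|$ for $|y|\le R$. Let $f_r$ be a radial mollification of $f_0$ at scale $r\le R$. The mollifier is even, and its second derivatives are even with mean zero. Hence
$$|f_r-f_0|\le\kappa r,\qquad |\nabla^2f_r|\le C\kappa/r.$$
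So on each ball of radius $r$, the function $f_0$ is within $C\kappa r$ of an affine function. Its graph is therefore $(C\kappa,R/2)$-flat. This covers small Zygmund seminorm, and condition (C) is automatic when $R=\infty$.

The space $H^{1+d/2}$ embeds in $B^1_{\infty,\infty}$, and Schwartz functions are dense in it. Thus each $f_0\in H^{1+d/2}$ is bounded, which gives (C), and we can take $\kappa\to0$ as $R\to0$.

**(b)** Let $\omega$ be a positive increasing modulus of continuity of $\nabla f_0$. For every $R$, the graph is $(C\omega(2R),R)$-flat, with $e(p,r)$ equal to its normal $\nu_0(p)$.

For small $t$, apply Theorem 1 with $R$ a large fixed multiple of $t^{1/m}$. By (ii), the flow does not depend on this choice. Let $q\in\Gamma(t)$ and let $p\in\Gamma_0$ be nearest to $q$. Comparing (1.1) with (6.5) gives
$$|q-p|\le t^{1/m},\qquad |\nu(q)-\nu_0(p)|\le C\omega(Ct^{1/m}).$$

So the vertical component of $\nu$ has a positive lower bound, for a time depending only on $\omega$ and $\|\nabla f_0\|_\infty$. Each vertical line runs from $\Omega^-$ to $\Omega^+$ and can cross only in that direction. Hence $\Gamma(t)$ is the graph of a Lipschitz function $f(t)$. The same bounds give $\|f(t)-f_0\|_{C^1}\to0$, at a rate depending only on $\omega$ and $\|\nabla f_0\|_\infty$.

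A convergent sequence of data in $BUC^1$ has a common modulus and a common Lipschitz bound, so this convergence is uniform along the sequence. For $t\ge t_*>0$, interpolate between (1.3) and the curvature bound in (1.2). This proves continuous dependence in $C([0,T];BUC^1)$.

Any solution in this class is uniformly $(\varepsilon_1,R')$-flat for some $R'>0$. Uniqueness follows from (ii).

**(c)** The graph is $(C\|\nabla f_0\|_\infty,\infty)$-flat with $e=e_n$. By (6.5), $|\nu-e_n|\le C\|\nabla f_0\|_\infty$ for all $t>0$. Conclude as in (b).

**(d)** The flow $\lambda\Gamma(\lambda^{-m}t)$ has the same initial value as $\Gamma$ and satisfies the hypothesis of (ii). So it equals $\Gamma(t)$. Dividing (1.3) by $t^{1/m}$ gives
$$\mathbf d\big(t^{-1/m}\Gamma'(t),\Gamma(1)\big)=O\big(t^{-(1-\beta)/m}\big).$$

**(e)** By Step 6, the solution given by Theorem 1 with initial value $\Gamma(t)$ continues the flow up to time $t+cR^m$. ∎
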